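\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\wh}{\widehat}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Wr}{\operatorname{Wr}}

\begin{document}

\title[Birkhoff's standard form problem]{Birkhoff's standard form problem and\\ additive models for Stokes data}
\author{Claude}
\date{Autonomous unpublished manuscript}

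\begin{abstract}
Spaces of Stokes data, such as the Sibuya varieties described by Euler continuants, are multiplicative analogues of spaces of polynomial differential systems. Birkhoff's standard form problem asks whether every multiplicative datum comes from an additive one with a pole of the same order: is every linear system of size $n$ and Poincar\'e rank $r$ meromorphically equivalent to $zy'=B(z)y$ with $B$ polynomial of degree at most $r$? This was known for $n\le 3$. We solve the problem for all $n$ and $r$. The answer is affirmative if and only if $n\le3$, or $n=4$ and $r\le3$, or $n=5$ and $r=1$. There are also counterexamples without ramification. On the other hand, we prove that degree $2r$ always suffices, whatever the size. For trivial monodromy we obtain the optimal bound, which applies to all finite dimensional modules over the Boalch algebras of Fairon and Fern\'andez.
\end{abstract}

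\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Euler continuants as Stokes data}
The Euler continuants
\[
x_1,\qquad x_1x_2+1,\qquad x_1x_2x_3+x_1+x_3,\qquad\dots
\]
are the entries of alternating products of upper and lower unipotent $2\times2$ matrices. Such products occur in Sibuya's study \cite{Si} of the equation $y''=p(z)y$, where the factors are Stokes matrices. Boalch \cite{B18} recognised the resulting spaces as multiplicative analogues of the quiver varieties of the quiver $\Gamma_N$ with two vertices and $N$ parallel arrows. Fairon and Fern\'andez \cite{FF} lifted their Poisson geometry to a noncommutative algebra $\Bc(\Gamma_N)$, obtained by inverting two continuants in the path algebra of the double of $\Gamma_N$. Its finite dimensional complex modules are the Stokes data of the systems with exponential factors $\pm z^{N+1}$ and trivial monodromy. Arbitrary monodromy and further exponential factors lead to Boalch's fission spaces \cite{B14}.

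The words \emph{additive} and \emph{multiplicative} refer here to the two sides of the Riemann--Hilbert correspondence. On the additive side are the coefficients of a polynomial differential system, and on the multiplicative side are its Stokes data. The algebraic approach treats all modules alike, simple or not. It therefore raises the question of whether \emph{every} multiplicative datum comes from an additive one with a pole of the same order. This is a classical problem of Birkhoff, and it is the subject of this article.

\subsection{Birkhoff's problem}
Consider a system of $n$ linear equations
\begin{equation}\label{eq:system}
z\frac{dy}{dz}=A(z)\,y,\qquad A(z)=A_rz^r+A_{r-1}z^{r-1}+\cdots,\qquad r\ge1,
\end{equation}
where the Laurent series $A$ converges for large $|z|$. If $A_r\ne0$, the integer $r$ is the \emph{Poincar\'e rank}. Two systems are \emph{meromorphically equivalent} if they are related by a change of unknown $y=T(z)\tilde y$, with $T$ and $T^{-1}$ meromorphic at infinity. A \emph{standard form of degree at most $R$} for \eqref{eq:system} is a meromorphically equivalent system whose matrix is a polynomial of degree at most $R$. Birkhoff's problem asks whether \eqref{eq:system} always has a standard form of degree at most $r$.

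Birkhoff \cite{Bi} asserted in 1913 that this can be achieved even with $T$ holomorphic and invertible at infinity. Gantmacher \cite{Ga} and Masani \cite{Ma} refuted that assertion with triangular systems of size two, but their examples are repaired by a meromorphic $T$. Turrittin \cite{Tu} showed that a standard form of some degree always exists, and that degree $r$ suffices if $A_r$ has distinct eigenvalues. The problem was solved affirmatively for $n=2$ by Jurkat, Lutz and Peyerimhoff \cite{JLP}, for $n=3$ by Balser \cite{Ba89}, and for irreducible systems by Bolibruch \cite{Bo94}. Some reducible systems were treated in \cite{BB,Bo99}, including those of size four or five with two irreducible blocks. See \cite{Ba04} for a survey. As far as we know, no size $n\ge4$ had been decided, and the known general bounds on the degree of a standard form grow with $n$, see \cite{GV}.

\subsection{Main results}
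Our main result, Theorem \ref{thm:main}, solves Birkhoff's problem for every size and every Poincar\'e rank. The answer is affirmative \emph{if and only if}
\begin{equation}\label{eq:list}
n\le3,\qquad\text{or}\qquad n=4\text{ and }r\le3,\qquad\text{or}\qquad n=5\text{ and }r=1.
\end{equation}
For instance, the system
\begin{equation}\label{eq:explicit}
z\frac{dy}{dz}=\begin{pmatrix}0&0&0&0\\ 1&z^4&z^3&0\\ z&z^4+z^{-1}&z^4-1&0\\ 1&z^2&z&0\end{pmatrix}y
\end{equation}
has no standard form of degree four. The middle block of \eqref{eq:explicit} has ramified exponential factors, as does Sibuya's equation with a potential of odd degree. Ramification is not the cause of the failure, however. Theorem \ref{thm:untwisted} gives, for every $r$, a counterexample with exponential factors $z^r,2z^r,\dots,17z^r$. Its Stokes data form a point of one of the untwisted fission spaces of \cite{B14}.

We then prove a corrected form of Birkhoff's assertion. By Theorem \ref{thm:double}, \emph{every system \eqref{eq:system} has a standard form of degree at most $2r$}, independently of $n$. Some systems need degree at least $3r/2$. If the monodromy is trivial, Theorem \ref{thm:line} gives an equivalent system $dy/dz=B(z)y$ with $B$ polynomial of degree at most $2r-2$, and this bound is optimal. In particular, every finite dimensional $\Bc(\Gamma_N)$-module is the Stokes datum of a polynomial system of degree at most $2N$.

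We use the language of vector bundles on $\mathbb P^1$, and several tools come from Bolibruch's work on Hilbert's twenty-first problem and on Birkhoff's problem \cite{AB,Bo94}. These are the bound on splitting types, the permutation lemma, and the use of a Jordan block to order the exponents. The new mechanism is to enclose an irreducible system between two systems of size one, joined by a logarithm at infinity. This bounds the spread of the exponents at the origin, whereas the enclosed system needs a large spread. The bound $2r$ rests on a cyclic vector with prescribed formal exponents and on the idea behind Lanczos' tridiagonalisation \cite{La}.

\medskip
\noindent\textbf{Layout of the article.} Section \ref{sec:prelim} translates the problem into a question on lattices. In Section \ref{sec:negative} we state the main theorem and construct the counterexamples. The affirmative cases are proved in Section \ref{sec:positive}. Section \ref{sec:double} establishes the general bounds and records what remains open.

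\section{Connections and lattices}\label{sec:prelim}

We put $\theta=z\,d/dz$, $K=\CC(\!(z^{-1})\!)$ and $\OO=\CC[\![z^{-1}]\!]$. The degree of a series in $K$ is its largest exponent. The image of $\theta\colon K\to K$ consists of the series without constant term.

\subsection{Birkhoff pairs}
A \emph{connection} is a free $\CC[z^{\pm1}]$-module $V$ of finite rank, with a $\CC$-linear operator $\theta$ satisfying the Leibniz rule, which contains a \emph{logarithmic lattice}. The latter is the $\CC[z]$-span $\Lambda$ of a basis such that $\theta\Lambda\subset\Lambda$. A basis $y=(y_i)$ of $V$ gives a system $\theta y=Ay$.

Every system \eqref{eq:system} is meromorphically equivalent to one arising in this way: extend its sheaf of solutions to $\CC^\times$ and put a regular singularity at the origin. A meromorphic equivalence between two systems arising in this way is given by a matrix of Laurent polynomials, since it continues to $\CC^\times$ and has moderate growth at the origin. See \cite{Tu} and \cite[Chapter 12]{PS}.

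Write $\wh V=K\otimes V$. An $\OO$-lattice $L\subset\wh V$ is an \emph{$R$-lattice} if $\theta L\subset z^RL$. A pair $(\Lambda,L)$ defines a vector bundle $E(\Lambda,L)$ on $\mathbb P^1$, with
\[
H^0=\Lambda\cap L,\qquad H^1=\wh V/(\Lambda+L).
\]
Subconnections and quotients inherit lattices, and we obtain exact sequences of bundles.

\begin{defn}
A \emph{Birkhoff pair of order $R$} consists of a logarithmic lattice $\Lambda$ and an $R$-lattice $L$ such that $E(\Lambda,L)$ is trivial. Equivalently, $\wh V=\Lambda\oplus z^{-1}L$.
\end{defn}

Taking a basis of $H^0$, we see that \emph{$V$ has a standard form of degree at most $R$ if and only if it has a Birkhoff pair of order $R$}. This property is preserved by duality.

\subsection{Lattices at the origin}
The \emph{residue} of $\Lambda$ is the action of $\theta$ on $\Lambda/z\Lambda$, and its eigenvalues are the \emph{exponents} of $\Lambda$. Logarithmic lattices correspond to $\theta$-stable lattices in $\CC(\!(z)\!)\otimes V$. For each half-open interval of length one, there is a \emph{Deligne lattice} whose exponents have real parts in that interval. Its completion has a basis $f_1,\dots,f_n$ with $\theta f_i\in\CC f_1+\dots+\CC f_i$. For integers $\lambda_1\ge\dots\ge\lambda_n$, the vectors $z^{-\lambda_i}f_i$ then define a logarithmic lattice $\Lambda(\lambda)$.

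\begin{lem}\label{lem:zero}
Suppose that the residue of $\Lambda(0)$ is a single nilpotent Jordan block. Then every logarithmic lattice is of the form $\Lambda(\lambda)$, and the completion of a subconnection of rank $k$ is spanned by $f_1,\dots,f_k$.
\end{lem}
\begin{proof}
A closed $\theta$-stable subspace of $\CC(\!(z)\!)\otimes V$ decomposes along the generalised eigenspaces $z^j(\CC f_1+\dots+\CC f_n)$ of $\theta$. The only stable subspaces of such an eigenspace are the $z^j(\CC f_1+\dots+\CC f_i)$.
\end{proof}

\subsection{Lattices at infinity}
We recall the Hukuhara--Turrittin--Levelt theorem \cite[Chapter 3]{PS}. There is a decomposition $\wh V=\bigoplus_q\wh V_q$, indexed by representatives of the Galois orbits of the \emph{exponential factors} $q$. These are polynomials without constant term in a fractional power of $z$. Each $\wh V_q$ is a vector space over $K(q)$ with a basis such that
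\begin{equation}\label{eq:HTL}
\theta e_i=(\theta q+\beta_i)e_i+\delta_ie_{i-1},\qquad \beta_i\in\CC,\quad \delta_i\in\{0,1\},
\end{equation}
where $\delta_i=0$ unless $i>1$ and $\beta_i=\beta_{i-1}$. An $r$-lattice exists if and only if all $q$ have degree at most $r$. We call $V$ \emph{untwisted} if all $q$ lie in $\CC[z]$, and \emph{twisted} otherwise.

Define the \emph{norm} by $\nu(\sum g_ie_i)=\max(\deg g_i+\re\beta_i)$, the maximum being taken over all summands. Its sublevel sets are the canonical lattices of Deligne and Malgrange \cite{Mal}. They are $r$-lattices whenever $r$-lattices exist. By \eqref{eq:HTL}, a nonzero horizontal map $f$ satisfies $\nu(fv)\le\nu(v)$, with equality for some $v\neq0$.

Every lattice $L$ has a basis which is orthogonal for $\nu$. We call the norms of its members the \emph{weights} of $L$. Their sum is the norm of a generator of $\det L$, whence the Fuchs relation
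\begin{equation}\label{eq:fuchs}
\deg E(\Lambda,L)=\sum(\text{weights of }L)-\sum\re(\text{exponents of }\Lambda).
\end{equation}

\begin{lem}\label{lem:split}
Let $\wh V=\bigoplus_bM_b$ be a $\theta$-stable decomposition such that $z^{-r}\theta-c_b$ is topologically nilpotent on $M_b$, for distinct constants $c_b$. Then every $r$-lattice $L$ is the direct sum of the $L\cap M_b$.
\end{lem}
\begin{proof}
Let $L'=\bigoplus_b(L\cap M_b)$, and let $L''$ be the sum of the projections of $L$. The summands of the finite dimensional space $L''/L'$ are generalised eigenspaces of $z^{-r}\theta$. Hence the stable subspace $L/L'$ decomposes along them.
\end{proof}

\begin{lem}\label{lem:log}
Let $M$ have a $K$-basis $e_1,\dots,e_k$ with $\theta e_i=pe_i+e_{i-1}$, where $e_0=0$ and $p\in z\CC[z]$ has degree at most $R$. Let $L\subset M$ be an $R$-lattice, and let $\mu_i$ be the largest degree of the $e_i$-coefficient of a vector in $L\cap(Ke_1+\dots+Ke_i)$. Then $\mu_{i+1}\le\mu_i+R$, and $\nu(v)\le\mu_1+(k-1)R$ for all $v\in L$.
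\end{lem}
\begin{proof}
Let $v=\sum_{i\le j}g_ie_i\in L$ with $j\ge2$ and $g_j\ne0$. The vector
\[
v'=z^{-R}\big(\theta-p-g_j^{-1}\theta g_j\big)v\in L
\]
lies in the span of $e_1,\dots,e_{j-1}$. Its last coefficient is $z^{-R}g_j\big(1+\theta(g_{j-1}/g_j)\big)$, which has degree at least $\deg g_j-R$. This proves the first claim.

Let $u\in\bigoplus\CC e_i$ be the leading coefficient of $v$, and let $J$ be the map $e_i\mapsto e_{i-1}$. The coefficient of $z^{\nu(v)-R}$ in $v'$ is $(\nu(v)-\deg g_j+J)u$. This is nonzero, because $\nu(v)=\deg g_j$ implies that $u$ involves $e_j$. So $\nu(v')=\nu(v)-R$, and the second claim follows by iteration.
\end{proof}

\subsection{Splitting types}
Let $d_1\ge\dots\ge d_n$ be the splitting type of $E(\Lambda,L)$. Thus $\Lambda$ has a basis $b_1,\dots,b_n$ such that the vectors $g_i=z^{d_i}b_i$ form a basis of $L$. If $L$ is an $r$-lattice, then
\begin{equation}\label{eq:gap}
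\theta b_i=\sum_jc_{ij}b_j,\qquad c_{ij}\in\CC[z],\quad\deg c_{ij}\le r+d_j-d_i.
\end{equation}
In particular, \emph{if $d_k-d_{k+1}>r$, then $b_1,\dots,b_k$ span a subconnection}. The next statement is a form of the permutation lemma \cite{AB}.

\begin{lem}\label{lem:perm}
Let $e_1,\dots,e_n$ be a basis of $L$ such that $g_1,\dots,g_i,e_{i+1},\dots,e_n$ is a basis of $L$ for every $i$. If $L'$ is spanned by the $z^{-d_i}e_i$, then $E(\Lambda,L')$ is trivial.
\end{lem}
\begin{proof}
We may add to $g_i$ constant multiples of the $g_j$ with $j<i$, and rescale it. So we may assume that $g_i\equiv e_i$ modulo $e_{i+1},\dots,e_n$ and $z^{-1}L$. Order the monomials $z^ke_i$ by decreasing $k$, and then by increasing $i$. The leading monomials of the elements of $\Lambda$ are the $z^ke_i$ with $k\ge-d_i$. These are exactly the monomials outside $z^{-1}L'$, so $\wh V=\Lambda\oplus z^{-1}L'$.
\end{proof}

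By the exchange lemma, every basis of $L$ satisfies the hypothesis after reordering. The lemma concerns only vector bundles, so it also holds with $0$ and $\infty$ interchanged.

\section{The solution of Birkhoff's problem}\label{sec:negative}

\subsection{The result}

\begin{thm}\label{thm:main}
Let $n,r\ge1$. Every system of size $n$ and Poincar\'e rank at most $r$ has a standard form of degree at most $r$ if and only if $(n,r)$ satisfies \eqref{eq:list}.
\end{thm}

\begin{thm}\label{thm:untwisted}
For every $r\ge1$ there is an untwisted system of Poincar\'e rank $r$, with exponential factors $z^r,2z^r,\dots,17z^r$, which has no standard form of degree at most $r$.
\end{thm}

The necessity of \eqref{eq:list} follows from Propositions \ref{prop:four} and \ref{prop:five}. We postpone its sufficiency to Section \ref{sec:positive}. Theorem \ref{thm:untwisted} is proved in \S\ref{ss:untwisted}.

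\subsection{Preparation for the proof}\label{ss:prep}
Let $M$ be a $K$-vector space with basis $u_0,\dots,u_{m-1}$, and let $\rho_0,\dots,\rho_{m-1}$ be integers representing all classes modulo $m$. Put
\begin{equation}\label{eq:rho}
\rho\Big(\sum g_iu_i\Big)=\max_i\,(m\deg g_i+\rho_i).
\end{equation}
Every integer is the value of $\rho$ on exactly one monomial $z^ku_i$. We shall use Sylvester's formula: for coprime $m,m'\geq1$, the largest integer outside $m\ZZ_{\ge0}+m'\ZZ_{\ge0}$ is $(m-1)(m'-1)-1$.

\begin{lem}\label{lem:semigroup}
Let $L\subset M$ be a lattice which is stable under an operator lowering $\rho$ by exactly $mk+1$, where $k\ge0$. Let $j=\max\rho(L)$. Then $L$ contains every $v$ with $\rho(v)\le j-m(m-1)k$.
\end{lem}
\begin{proof}
The set $\rho(L)$ is stable under subtracting $m$ and $mk+1$. It therefore contains all integers up to $j-m(m-1)k$. Cancel leading monomials successively, and use that $L$ contains all vectors with $\rho$ sufficiently small.
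\end{proof}

Put $\eta=\theta-z^r$. The next two counterexamples have rank $n=m+2$ and a basis $w,u_0,\dots,u_{m-1},x$, with $\theta w=0$. The vectors $w,u_i$ span a subconnection $V'$. We write $W_1$ for the span of $w$, and put
\[
U=V'/W_1,\qquad W_2=V/V'.
\]
Both examples have the following properties.
\begin{enumerate}
\item[(a)] The basis spans a logarithmic lattice $\Lambda^0$ whose residue is a single nilpotent Jordan block.
\item[(b)] There is a function \eqref{eq:rho} on $\wh U$ which $\eta$ raises by exactly $rm-1$.
\item[(c)] There is $\hat x\in x+\wh V'$ with $\theta\hat x=w$.
\end{enumerate}
By (b), the operator $\theta$ is bijective on $\wh U$ and raises $\rho$ by $rm$, and all exponential factors of $U$ have degree $r$. Hence $V$ has an $r$-lattice but no $(r-1)$-lattice, and
\begin{equation}\label{eq:decomp}
\wh V=(Kw\oplus K\hat x)\oplus M,
\end{equation}
where $M\subset\wh V'$ is $\theta$-stable and maps isomorphically onto $\wh U$.

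Suppose that $V$ has a standard form of degree at most $R$, where $R\ge r$. Then $\wh V=\Lambda\oplus L$ for a logarithmic lattice $\Lambda$ and an $R$-lattice $L$. By Lemma \ref{lem:zero} we have $\Lambda=\Lambda(\lambda)$, where $\Lambda(0)=\Lambda^0$. After multiplying both lattices by a power of $z$, we may assume that $\lambda_n=0$. Let $z^{k_1}\OO w$ and $z^{k_2}\OO x$ be the lattices induced by $L$ on $\wh W_1$ and $\wh W_2$.

\begin{lem}\label{lem:sandwich}
We have $k_1\le-\lambda_1-1$, $k_2\ge-1$ and $k_2-k_1\le R+m(R-r)$.
\end{lem}
\begin{proof}
The lattices induced by $\Lambda$ on $W_1$ and $W_2$ are $z^{-\lambda_1}\CC[z]w$ and $\CC[z]x$. The first two inequalities express the vanishing of $H^0$ on $W_1$ and of $H^1$ on $W_2$.

Take $v\in L$ whose $x$-coefficient has degree $k_2$, and let $v_M$ be its component in $M$. If $v_M\ne0$, then $v_M,\dots,\eta^{m-1}v_M$ have distinct values of $\rho$ modulo $m$, so they form a basis of $M$. In all cases we get
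\[
\eta^mv_M=\sum_{i<m}p_i\eta^iv_M,\qquad \deg p_i<r(m-i).
\]
Therefore $z^{-Rm}(\eta^m-\sum p_i\eta^i)v$ lies in $L\cap(Kw\oplus K\hat x)$. Since $\eta$ raises degrees on $\wh W_2$ by exactly $r$, the $\hat x$-coefficient of this vector has degree $k_2-m(R-r)$. Now apply Lemma \ref{lem:log} to the basis $w,\hat x$.
\end{proof}

\subsection{Size four}
For $r\ge4$, put $t=r-2$ and define $V$ by $\theta w=0$ and
\begin{equation}\label{eq:four}
\eta u_0=z^{t}u_1+w,\qquad \eta u_1=(1+z^{r+1})u_0+z^2w,\qquad \theta x=z^2u_0+u_1+w.
\end{equation}
For $r=4$, the basis $w,u_0,z^{-1}u_1,x$ gives the system \eqref{eq:explicit}.

\begin{prop}\label{prop:four}
The connection \eqref{eq:four} has no standard form of degree at most $r$.
\end{prop}
\begin{proof}
\textbf{Step 1: The formal decomposition.} Property (a) is clear, and (b) holds with $\rho_0=0$ and $\rho_1=3$. We have
\[
\theta(x-z^{-t}u_0)=tz^{-t}u_0+(1-z^{-t})w.
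\]
Let $\xi=\xi_0u_0+\xi_1u_1$ solve $\theta\xi\equiv tz^{-t}u_0$ modulo $w$. Then $\rho(\xi)=4-4r$, so $\deg\xi_0=2-2r$ and $\deg\xi_1\le-2r$. It follows that
\[
\theta(x-z^{-t}u_0-\xi)=(1+g)w,\qquad g=-z^{-t}-\xi_0-z^2\xi_1.
\]
The series $g$ has negative degree, so adding a multiple of $w$ gives a vector $\hat x$ as in (c). Note that \emph{the $u_1$-coordinate of $\hat x$ has degree at most $-2r$}.

Next, \eqref{eq:four} gives
\[
(\eta z^{-t}\eta-1-z^{r+1})u_0=-tz^{-t}w.
\]
The operator on the left raises degrees on $Kw$ by exactly $2r-t$. Projecting along $M$, we find that \emph{the component of $u_0$ in $Kw$ has degree $-2r$}.

\textbf{Step 2: The lattices.} Suppose that $\wh V=\Lambda\oplus L$ as in \S\ref{ss:prep}, with $R=r$. By Lemma \ref{lem:sandwich},
\begin{equation}\label{eq:bounds}
\lambda_1\le r,\qquad k_1\ge-r-1,\qquad k_2\le r-1-\lambda_1.
\end{equation}
By Lemma \ref{lem:split}, the lattice $L$ decomposes along \eqref{eq:decomp}. By Lemma \ref{lem:semigroup}, applied to $z^{-r}\eta$, we have $L\cap M=\{\rho\le j\}$ for some $j$.

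The vectors $z^{-t}w,z^{-t}u_0,u_1,x$ span a logarithmic lattice. Its position relative to $\Lambda^0$ shows that it is $\Lambda(t,t,0,0)$. Hence the $f_3$-coordinate of $u_0$ and the $u_1$-coordinate of $f_2$ are divisible by $z^t$. Moreover, $u_0$ does not involve $f_4$, and $f_1$ is a multiple of $w$. Put
\[
i=\min(\lambda_2,\lambda_3+t),\qquad i'=\max(\lambda_3,\lambda_2-t).
\]
Then $z^{-i}u_0\in\Lambda$, and the $u_1$-coordinate of any element of $\Lambda$ lies in $z^{-i'}\CC[z]$. Both $i$ and $i'$ lie between $0$ and $\lambda_1$.

\textbf{Step 3: The contradiction.} The component of $z^{-i}u_0$ in $Kw$ has degree at most $-2r\le k_1$, so it lies in $L$. Since $\Lambda\cap L=0$, the component in $M$ does not lie in $L$. Thus $j<-2i$.

Let $\phi\colon\wh V\to\CC$ be the coefficient of $z^{-i'-1}$ in the $u_1$-coordinate. It vanishes on $\Lambda$. It also vanishes on $L\cap(Kw\oplus K\hat x)$, because $k_2-2r<-\lambda_1-1$ by \eqref{eq:bounds}. Since $\Lambda+L=\wh V$, it does not vanish on $L\cap M$. Thus $j\ge1-2i'$.

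We conclude that $i'>i$. With $s=\lambda_2-\lambda_3\ge0$ we have $i'-i=|s-t|-t$. Hence $s>2t=2r-4\ge r$, which contradicts $s\le\lambda_1\le r$.
\end{proof}

\subsection{Size at least five}
For $m\ge3$ and $r\ge1$, define $V_{m,r}$ by $\theta w=0$ and
\[
\eta u_i=u_{i+1}\quad(i<m-1),\qquad \eta u_{m-1}=z^{rm-1}u_0+w,\qquad\theta x=u_0+w.
\]

\begin{prop}\label{prop:five}
If $V_{m,r}$ has a standard form of degree at most $R$, then
\begin{equation}\label{eq:ineq}
2m^2(R-r)\ge rm(m-2)-2(m-1).
\end{equation}
In particular $R>r$ if $m\ge4$, or if $m=3$ and $r\ge2$.
\end{prop}
\begin{proof}
Property (a) is clear, and (b) holds with $\rho_i=(rm-1)i$. The solution $\xi=\sum\xi_iu_i$ of $\theta\xi\equiv u_0$ modulo $w$ has $\rho(\xi)<0$, so all $\xi_i$ have negative degree. As $\theta(x-\xi)=(1-\xi_{m-1})w$, property (c) holds too.

Take $\Lambda$ and $L$ as in \S\ref{ss:prep}. The bundle on $W_1$ has $h^1=h_1:=-\lambda_1-1-k_1$, and the bundle on $W_2$ has $h^0=h_2:=k_2+1$. The bundle on $V$ has no cohomology. By the long exact sequences, the induced pair $(\Lambda_U,L_U)$ on $U$ therefore has
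\[
h^0\le h_1,\qquad h^1\le h_2.
\]
Put $j=\max\rho(L_U)$, $c=(m-1)(rm-2)$ and $c'=m(m-1)(R-r)$.

The operator $z^{-R}\eta$ lowers $\rho$ by $m(R-r)+1$. By Lemma \ref{lem:semigroup}, and since $\Lambda\supset\Lambda^0$, we have $z^iu_0\in\Lambda_U\cap L_U$ for $0\le mi\le j-c'$. Hence
\[
mh_1\ge j-c'+1.
\]
Since $\Lambda\subset z^{-\lambda_1}\Lambda^0$, the values of $\rho$ on $\Lambda_U$ lie in $m\ZZ_{\ge0}+(rm-1)\ZZ_{\ge0}-m\lambda_1$. This set omits the integers $c-1-m\lambda_1-mi$ with $i\ge0$. Those among them which exceed $j$ are not values of $\rho$ on $\Lambda_U+L_U$, so the corresponding monomials are independent in $H^1$. Hence
\[
mh_2\ge c-1-m\lambda_1-j.
\]
Adding the two inequalities and using Lemma \ref{lem:sandwich}, we obtain
\[
c-c'\le m(\lambda_1+h_1+h_2)=m(k_2-k_1)\le mR+m^2(R-r).
\]
This is \eqref{eq:ineq}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:untwisted}}\label{ss:untwisted}
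Put $\ell=17$, $k_b=35^{b-1}$ for $1\le b\le\ell$, and $a=k_\ell$. Thus $\sum_{c<b}k_c\le k_b/2\ell$. We have not tried to minimise these numbers.

\textbf{Step 1: An operator with small solutions.} Let $\chi(\tau)=\prod_{b=1}^\ell(\tau+b)$ and $m=\ell a$. Consider operators
\[
P=\sum_{s=0}^{m}z^{m-s}P_s\Big(\frac d{dz}\Big),\qquad\deg P_s\le m-s,
\]
with $P_s=\chi^{a-s}Q_s$ for $s\le a$ and $Q_0=1$. Thus $\deg Q_s\le s(\ell-1)$. Such a $P$ is monic of order $m$ in $\theta$, with polynomial coefficients.

Write $(\epsilon)_j=\epsilon(\epsilon-1)\cdots(\epsilon-j+1)$, and let $\gamma_s$ be the coefficient of $\tau^{m-s}$ in $P_s$. The indicial polynomials of $P$ at the origin, and at infinity for the factor $\ee^{-bz}$, are respectively
\[
\sum_{s=0}^m\gamma_s(\epsilon)_{m-s},\qquad \sum_{s=0}^a\chi'(-b)^{a-s}Q_s(-b)\,(\epsilon)_{a-s}.
\]
We choose $P$ so that they equal $\epsilon^m$ and $\chi'(-b)^a(\epsilon+8a)^a$. This prescribes all $\gamma_s$ and all $Q_s(-b)$. For $s\ge2$ there is no obstruction, since $s(\ell-1)\ge\ell$. For $s=1$, Lagrange interpolation imposes the single condition
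\[
\ell\left(\binom a2+8a^2\right)=\binom m2,
\]
which holds because $\ell=17$.

Now substitute $z^r$ for $z$, and put $\Delta=8ra$ and $p_b=rbz^r$. Let $U$ be the dual of the connection defined by $P$. The cyclic vector of the latter is a linear form $\psi$ on $U$. The Deligne lattice $\Lambda^0_U$ has a single nilpotent Jordan block as residue. The form $\psi$ is polynomial on $\Lambda^0_U$, and its reduction modulo $z$ is nonzero on the kernel of the residue.

At infinity, each indicial polynomial has a single root. So $\wh U$ is the sum of $\ell$ blocks $\wh U_b$ of rank $a$ as in Lemma \ref{lem:log}, with $p=p_b$, and
\begin{equation}\label{eq:psi}
\deg\psi(v)\le\nu(v)-\Delta\qquad(v\in\wh U).
\end{equation}
Equality holds for the first basis vector $\xi_b$ of $\wh U_b$.

\textbf{Step 2: The connection.} Let $W$ have a basis $w_i$ with $\theta w_i=p_{b(i)}w_i+w_{i-1}$, where $w_0=0$ and the nondecreasing function $b(i)$ takes the value $b$ exactly $k_b$ times. Let $\Lambda^0_W$ be the span of this basis. The $w_i$ with $b(i)\le b$ span a subconnection $W_{\le b}$. The summand of $\wh W$ with exponential factor $bz^r$ is a block of rank $k_b$ as in Lemma \ref{lem:log}. Its rank one quotient gives a form $\phi_b\colon\wh W\to K$, equal to $1$ on the last $w_i$ with $b(i)=b$.

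For $w\in\Lambda^0_W$, let $V=W\oplus U$, with $\theta$ acting on $u\in U$ by $\theta u+\psi(u)w$. We choose $w$ such that:
\begin{itemize}
\item its reduction modulo $z$ is a cyclic vector for the residue of $\Lambda_W^0$;
\item for each $b$, the constant term of $\psi(\xi_b)\phi_b(w)$ is nonzero.
\end{itemize}
Each requirement is the nonvanishing of a linear form in $w$. None of these forms is zero, as one sees for the second kind by taking $w=z^\Delta w_i$ with $\phi_b(w_i)=1$. So $w$ exists.

By the first requirement, the residue of $\Lambda^0_W\oplus\Lambda^0_U$ is a single nilpotent Jordan block. By the second, $\xi_b$ does not lift to a vector killed by $\theta-p_b$. Hence each summand $\wh V_b$ of $\wh V$ is a single block of rank $k_b+a$ as in Lemma \ref{lem:log}.

\textbf{Step 3: The contradiction.} Suppose that $\wh V=\Lambda\oplus L$, with $\Lambda$ logarithmic and $L$ an $r$-lattice. By Lemma \ref{lem:zero}, we can multiply by a power of $z$ so that $\Lambda\cap W\supset\Lambda^0_W$ and the image of $\Lambda$ in $U$ lies in $\Lambda^0_U$. By Lemma \ref{lem:split}, $L$ is the sum of lattices in the $\wh V_b$. Let $\mu_{b,i}$ be their invariants from Lemma \ref{lem:log}, and put
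\[
X_b=\mu_{b,k_b}+ra+1,\qquad X=\max_bX_b.
\]
That lemma gives $\mu_{b,i}\ge X_b-3ra$ for $i\le k_b$, and $\mu_{b,i}\le X_b-1$ for $i>k_b$. Applied to $\wh U_b$, it also gives $\nu\le X-1$ on the image $L_U$ of $L$ in $\wh U$.

The bundle $E(\Lambda^0_U,L_U)$ has $H^1=0$. By \eqref{eq:fuchs} and Riemann--Roch, $\sum_bX_b\ge0$. Hence $X\ge0$ and $X_c\ge-\ell X$ for all $c$.

Choose $b$ with $X_b=X$. The bundle on $W_{\le b}$ defined by $\Lambda_W^0$ and $L$ has no sections, so its degree is negative. Thus
\[
0\ge\sum_{c\le b}k_c(X_c-3ra)\ge k_b(X-3ra)-\frac{k_b}{2\ell}(\ell X+3ra),
\]
which gives $X\le7ra<\Delta$. By \eqref{eq:psi}, the form $\psi$ has degree less than $-1$ on $L_U$. Hence the coefficient of $z^{-1}$ in $\psi$ is a nonzero functional on $\wh V$ which vanishes on $\Lambda+L$. This is a contradiction. \qed

\section{Proof of Theorem \ref{thm:main}: the affirmative cases}\label{sec:positive}

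In this section all exponential factors have degree at most $r$, and all Birkhoff pairs have order $r$.

\subsection{Preparation for the proof}

\begin{lem}\label{lem:glue}
Let $V$ have a filtration with successive quotients $U_1,\dots,U_s$, where $U_1$ is a subconnection. Let $(\Lambda_i,L_i)$ be a Birkhoff pair on $U_i$. Suppose that for all $i<j$:
\begin{enumerate}
\item[(G1)] no exponent of $\Lambda_i$ exceeds an exponent of $\Lambda_j$ by a positive integer;
\item[(G2)] no nonzero horizontal map $\wh U_i\to\wh U_j$ sends $L_i$ into $z^{-r-1}L_j$.
\end{enumerate}
Then $V$ has a Birkhoff pair. Condition \textup{(G2)} holds if the largest weight of $L_j$ exceeds the smallest weight of $L_i$ by less than $r+1$.
\end{lem}
\begin{proof}
Split the filtration of $\wh V$ over $K$. The off-diagonal blocks of $\theta$ lie in the spaces $H=\Hom_K(\wh U_j,\wh U_i)$, $i<j$. Changing the splitting by $g\in H$ changes that block by $\theta g$, and otherwise affects only blocks farther from the diagonal. So there is an $r$-lattice inducing the $L_i$, provided that
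\[
H=\theta H+z^r\Hom(L_j,L_i)
\]
for all $i<j$. A functional which vanishes on the second summand is the constant term of $\operatorname{tr}(f\,\cdot\,)$, for some $f\in z^{-r-1}\Hom(L_i,L_j)$. It vanishes on $\theta H$ if and only if $f$ is horizontal. So (G2) gives the required equality.

At the origin, the same argument produces a logarithmic lattice inducing the $\Lambda_i$, unless there is a nonzero formal horizontal $f\in z\Hom(\Lambda_i,\Lambda_j)$. The leading term of such an $f$ would contradict (G1). The resulting bundle is an iterated extension of trivial bundles, hence trivial.

Finally, a nonzero horizontal map preserves the norm of some member of an orthogonal basis of $L_i$. This gives the last claim.
\end{proof}

The next lemma is Bolibruch's theorem \cite{Bo94}, with the uniform bound that its proof provides.

\begin{lem}\label{lem:irred}
Let $U$ be irreducible of rank $n$. Every $r$-lattice $L$ belongs to a Birkhoff pair whose exponents have real parts differing by at most a constant depending on $n$ and $r$.
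\end{lem}
\begin{proof}
Take $\lambda_i=-inr$. By \eqref{eq:gap}, the splitting type of $E(\Lambda(\lambda),L)$ satisfies $d_1-d_n<nr$. Lemma \ref{lem:perm} at the origin gives a trivial bundle after replacing $\lambda_i$ by $\lambda_i-d_{\pi(i)}$, for some permutation $\pi$. The new sequence is still decreasing, so the new lattice is logarithmic.
\end{proof}

An irreducible connection $U$ of rank at least two cannot have a polynomial $q$ as its only exponential factor. Otherwise, twisting by $\ee^{-q}$ would give a regular singular connection on $\CC^\times$, which has a subconnection of rank one.

\begin{lem}\label{lem:two}
If $V$ has two composition factors and one of them has rank one, then $V$ has a Birkhoff pair.
\end{lem}
\begin{proof}
By duality, assume that there is a subconnection $W$ of rank one. Put $U=V/W$. The case $\rk U=1$ follows from Lemma \ref{lem:glue}, by taking both exponents with real part in $[0,1)$.

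Otherwise, write $\wh U=M'\oplus M''$, where $M'$ is the summand with the same exponential factor as $W$. The ranks $n',n''$ of these summands satisfy $n''>0$. Fix $r$-lattices $L',L''$ in them, and put
\[
L_k=z^{-kn''}L'\oplus z^{kn'}L''.
\]
The sum of the weights of $L_k$ does not depend on $k$. By Lemma \ref{lem:irred} and \eqref{eq:fuchs}, there are Birkhoff pairs $(\Lambda_k,L_k)$ with bounded exponents. So we can fix a Birkhoff pair on $W$ such that (G1) holds for all $k$. The horizontal maps $\wh W\to\wh U$ form a finite dimensional space and take values in $M'$. Hence (G2) holds for large $k$.
\end{proof}

\subsection{Irreducible connections of rank two and three}
Write $\bar\alpha(\Lambda)$ for the mean of the real parts of the exponents of $\Lambda$. For a Birkhoff pair it equals the mean of the weights, by \eqref{eq:fuchs}.

\begin{lem}\label{lem:rank2}
Let $U$ be irreducible of rank two, with a Deligne lattice $\Lambda$.
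\begin{enumerate}
\item[(i)] If $U$ is untwisted, it has a Birkhoff pair $(\Lambda,L)$ whose weights are within $r/2$ of $\bar\alpha(\Lambda)$.
\item[(ii)] If $U$ is twisted, it has a Birkhoff pair $(\Lambda',L)$ with weights $\bar\alpha(\Lambda')\pm\frac14$. Here $\Lambda'$ is obtained from $\Lambda$ by raising one exponent by an integer $s$, with $0\le s\le\max(0,2r-3)$.
\end{enumerate}
\end{lem}
\begin{proof}
By irreducibility, $y\wedge\theta y\ne0$ for every nonzero $y\in\Lambda$.

(i) The two exponential factors are distinct. Choose a basis $e_1,e_2$ as in \eqref{eq:HTL} such that the lattices $L_k=\OO z^ke_1\oplus\OO z^{-k}e_2$ give bundles of degree zero. If the $k$-th bundle is nontrivial, then $\Lambda\cap z^{-1}L_k$ contains a nonzero vector. Two such vectors for consecutive values of $k$ are proportional, since their wedge product is a polynomial of negative degree.

Suppose that the bundles are nontrivial for $k,\dots,k+r-1$. Then a single primitive vector $y=y_1e_1+y_2e_2\in\Lambda$ has $\deg y_1\le k-1$ and $\deg y_2\le-k-r$. So $y\wedge\theta y$ is a polynomial of negative degree, which is impossible. Hence any $r$ consecutive values of $k$ include one with a trivial bundle. This proves (i).

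(ii) Here $\wh U$ is a line over $\CC(\!(z^{-1/2})\!)$. For a suitable polynomial $p$, the operator $\theta-p$ raises $\nu$ by at most $r-\frac12$. Choose a basis $y,y'$ of $\Lambda$ with $\nu(y')-\nu(y)=h+\frac12$, where $h\ge0$ is an integer. If $h=0$, take $\Lambda'=\Lambda$ and let $L$ be the span of $y,y'$.

Suppose that $h\ge1$, and let $o$ be the order at the origin of the $f_2$-coordinate of $y$. Then $y\wedge\theta y=g\cdot y\wedge y'$, where $g$ is a nonzero polynomial divisible by $z^o$, of degree at most $r-1-h$. Hence $o+h\le r-1$, and $s:=2o+h\le2r-3$. Put
\[
\Lambda'=\Lambda(0,-s),\qquad L=\{\nu\le\nu(y)+o+h+\tfrac12\}.
\]
The bundle $E(\Lambda',L)$ has degree zero by \eqref{eq:fuchs}. It has the nowhere vanishing section $z^{o+h}y$, so it is trivial.
\end{proof}

\begin{lem}\label{lem:rank3}
Let $r=1$ and let $U$ be irreducible of rank three. There are $a\in\mathbb R$ and a Birkhoff pair on $U$ whose exponents have real parts in $[a,a+1]$ and whose weights lie in $[a-\frac23,a+\frac{13}9]$.
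\end{lem}
\begin{proof}
Choose a Deligne lattice $\Lambda$ whose exponents have real parts in $[a,a+\frac23]$, one of them equal to $a$. Let $\Lambda'\subset\Lambda$ be a logarithmic lattice of colength one which raises that exponent by one. Both $\bar\alpha(\Lambda)$ and $\bar\alpha(\Lambda')$ lie in $[a,a+\frac79]$.

Refine the sublevel sets of $\nu$ by flags stable under $z^{-1}\theta$. This gives a chain of $1$-lattices with one-dimensional successive quotients. The weights of each member lie in an interval of length one, so they are within $\frac23$ of their mean. Let $L\subset L'$ be the consecutive members for which $E(\Lambda,L)$ and $E(\Lambda',L')$ have degree zero. It suffices to show that one of these two bundles is trivial.

If the first is not, then by \eqref{eq:gap} its splitting type is $(1,0,-1)$. Moreover $c_{13}=0$, and $c_{12},c_{23}$ are nonzero constants. Thus $b_1$ generates $\Lambda$ under $z$ and $\theta$, so $b_1\notin\Lambda'$. Also, $z^{-1}\theta$ has no eigenvector in the plane of $L/z^{-1}L$ spanned by $zb_1$ and $b_2$.

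Let $y\in\Lambda'\cap z^{-1}L'$. Then $y$ lies in $\Lambda\cap L=\CC b_1+\CC zb_1+\CC b_2$. Its image in $L/z^{-1}L$ lies both in that plane and in the stable line $z^{-1}L'/z^{-1}L$, so it is zero. Hence $y\in\CC b_1\cap\Lambda'=0$, and $E(\Lambda',L')$ is trivial.
\end{proof}

\subsection{Conclusion of the proof}
Suppose that $(n,r)$ satisfies \eqref{eq:list}. We apply Lemma \ref{lem:glue} to a composition series of $V$. On a factor of rank one, the weight of a Birkhoff pair is the real part of its exponent, which can be shifted by any integer. By Lemmas \ref{lem:irred} and \ref{lem:two}, three cases remain.

\textbf{Case 1: All factors have rank at most two, and either $r=1$ or none is twisted.} Use the Deligne lattices for $[0,1)$ and Lemma \ref{lem:rank2}. All weights lie in $[-\frac r2,1+\frac r2)$, so (G1) and (G2) hold. This case does not use any bound on $n$.

\textbf{Case 2: $n=4$, $r\le3$, and some factor $U$ of rank two is twisted.} The integer $s$ of Lemma \ref{lem:rank2}(ii) is then at most $r$. There are no nonzero horizontal maps between $\wh U$ and an untwisted factor.

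Suppose that $U$ is the first or the last factor and the others are untwisted. Treat the others as in Case 1, and multiply the pair on $U$ by a suitable power of $z$ to get (G1).

Suppose that the factors are $W_1,U,W_2$, in this order. If the exponents of $W_1$ and $W_2$ are not congruent modulo $\ZZ$, then (G2) is vacuous, and we shift them to get (G1). Otherwise, let $\alpha$ be the exponent of $W_1$. Apply Lemma \ref{lem:rank2}(ii) to a Deligne lattice for an interval containing $\re\alpha$, and give $W_2$ the exponent $\alpha+s$. Then (G1) holds, and (G2) holds because $s\le r$.

Suppose that there are two twisted factors. Apply Lemma \ref{lem:rank2}(ii) to the first with the interval $[0,1)$, obtaining an integer $s_1$. Apply it to the second with the interval $[s_1,s_1+1)$, obtaining $s_2$. Then (G1) holds. The mean weight of the second pair exceeds that of the first by less than $1+\frac12(s_1+s_2)\le r+1$. A nonzero horizontal map between the two factors is an isomorphism, so taking determinants gives (G2).

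\textbf{Case 3: $n=5$, $r=1$, and some factor $U$ has rank three.} Take $a$ and the pair on $U$ from Lemma \ref{lem:rank3}. By duality, we may assume that a factor of rank two, if there is one, precedes $U$. Use the Deligne lattices for $[a,a+1)$ on the factors before $U$, and those for $(a,a+1]$ on the factors after $U$. Then (G1) holds.

By Lemma \ref{lem:rank2}, the weights before $U$ are at least $a-\frac12$. The weights after $U$ are at most $a+1$. All differences relevant to (G2) are therefore at most $\frac{13}9+\frac12<2$.

This completes the proof of Theorem \ref{thm:main}. \qed

\section{Standard forms after doubling the Poincar\'e rank}\label{sec:double}

\subsection{The result}

\begin{thm}\label{thm:double}
Every system of Poincar\'e rank at most $r$, where $r\ge1$, has a standard form of degree at most $2r$. For every $r\ge1$ there is such a system of size $2r+4$ all of whose standard forms have degree at least $3r/2$.
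\end{thm}

\begin{thm}\label{thm:line}
Every system of Poincar\'e rank at most $r$, where $r\ge1$, with trivial monodromy is meromorphically equivalent to $dy/dz=B(z)y$ with $B$ polynomial of degree at most $2r-2$. For $r\ge2$ this bound is attained by the equation $y'''=z^{3r-4}y$.
\end{thm}

The representation spaces of $\Bc(\Gamma_N)$ are reduced fission spaces \cite{B18,FF}. Their points are the Stokes data of systems with trivial monodromy and $r=N+1$ \cite{B14}. We thus obtain the following consequence.

\begin{cor}
Every finite dimensional complex $\Bc(\Gamma_N)$-module is the Stokes datum of a system $dy/dz=B(z)y$ with $B$ polynomial of degree at most $2N$.
\end{cor}

\subsection{A cyclic lattice}
Let $V$ have rank $n$ and exponential factors of degree at most $r$. Put $T=z^{-r}\theta$, and let $\Lambda$ be the Deligne lattice for $(-1,0]$.

\begin{prop}\label{prop:cyclic}
There is an $r$-lattice $L^0$ with a basis $v,Tv,\dots,T^{n-1}v$ such that, for every nonzero proper subconnection $V'$, the bundles induced by $E(\Lambda,L^0)$ satisfy
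\[
\deg E_{V/V'}\ge0,\qquad\deg E_{V'}<2\rk V'.
\]
If the monodromy is trivial, then $\deg E_{V'}<\rk V'$.
\end{prop}
\begin{proof}
\textbf{Step 1: Wronskians.} Let $\mathcal S$ be the ring of formal sums $\sum_\gamma z^\gamma P_\gamma(\log z)$, with $P_\gamma$ polynomial and finitely many terms in each right half-plane. Write $y\sim\ee^qz^\epsilon$ if $\ee^{-q}y\in\mathcal S$ is a nonzero constant times $z^\epsilon$, plus terms whose exponents have smaller real part. Such an element is invertible.

Suppose that $y_a\sim\ee^{q_a}z^{\epsilon_a}$ for $1\le a\le k$, where the pairs $(q_a,\epsilon_a)$ are distinct and $\deg q_a\le r$. Put $d_{ab}=\deg(q_a-q_b)$ if $q_a\ne q_b$, and $d_{ab}=0$ otherwise. With $D=\theta-y_1^{-1}\theta y_1$, the Wronskian with respect to $\theta$ satisfies
\[
\Wr(y_1,\dots,y_k)=y_1\Wr(Dy_2,\dots,Dy_k),\qquad Dy_b\sim\ee^{q_b}z^{\epsilon_b+d_{1b}}.
\]
The new pairs are again distinct. By induction,
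\begin{equation}\label{eq:wronski}
\Wr(y_1,\dots,y_k)\sim\ee^{\sum q_a}z^{\sum\epsilon_a+\sum_{a<b}d_{ab}}.
\end{equation}
The monic operator of order $k$ which kills the $y_a$ is the product of the successive operators $D$. So its coefficient of $\theta^{k-i}$ involves only exponents of real part at most $ri$.

\textbf{Step 2: The vector $v$.} List the exponential factors $q_1,\dots,q_n$ of $V$, with all conjugates and multiplicities. If $q_a$ is the $i$-th of $k$ equal factors, put
\[
t_a=\frac12\sum_{b\ne a}(r-d_{ab})+\frac{k+1}2-i.
\]
For a subset $I\subset\{1,\dots,n\}$, put $\sigma(I)=\sum_{a\in I}t_a-\sum_{a<b\text{ in }I}(r-d_{ab})$. Then
\begin{equation}\label{eq:sigma}
\sigma(I)\ge0,\qquad\sigma(\{1,\dots,n\})=0.
\end{equation}
Indeed, $\sigma(I)$ is $\frac12\sum_{a\in I,\,b\notin I}(r-d_{ab})$ plus the sum of the terms $\frac{k+1}2-i$. If $I$ contains $l$ of $k$ equal factors, they contribute at least $\frac r2l(k-l)$ to the first sum and at least $-\frac12l(k-l)$ to the second.

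In each summand \eqref{eq:HTL}, take the vector $\sum_iz^{n_i}e_i$. Choose the integers $n_i$ so that $\epsilon_a:=n_i+\beta_i$ has real part in $[t_a,t_a+1)$, where $a$ is the index of the $i$-th copy of $q$. This is consistent for conjugate factors, which have the same $t_a$. Let $v$ be the sum of these vectors.

A \emph{solution} is a horizontal $K$-linear map $\wh V\to\ee^q\mathcal S$. By \eqref{eq:HTL}, the solutions with a given $q$ have a basis whose $i$-th member kills $e_1,\dots,e_{i-1}$, sends $e_i$ to $\ee^qz^{\beta_i}$, and sends each $e_j$ into $\ee^qz^{\beta_j}\CC[\log z]$. Among equal factors, the numbers $\re\epsilon_a$ decrease strictly with $i$. Hence the values of these solutions on $v$ satisfy $y_a\sim\ee^{q_a}z^{\epsilon_a}$.

\textbf{Step 3: Degrees.} Let $Q$ be a quotient of $V$ of rank $k$, and let $\bar v$ be the image of $v$. For each $q$, the solutions of $Q$ form a subspace of those of $V$. Taking echelon bases, we find a set $I$ of $k$ indices and solutions of $Q$ whose values on $\bar v$ are $\sim\ee^{q_a}z^{\epsilon_a}$, $a\in I$.

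By Step 1, the vectors $\bar v,\dots,T^{k-1}\bar v$ form a basis of $\wh Q$ and span an $r$-lattice. For $Q=V$ this defines $L^0$. For general $Q$, this lattice is the image of $L^0$. From \eqref{eq:wronski} and \eqref{eq:fuchs} we get
\[
\deg E_Q=\sigma(I)+\sum_{a\in I}(\re\epsilon_a-t_a)-\sum\re(\text{exponents on }Q).
\]
By \eqref{eq:sigma}, this is nonnegative. Subtracting it, for $Q=V/V'$, from the same formula for $V$ gives
\[
\deg E_{V'}\le\sum_{a\notin I}(\re\epsilon_a-t_a)-\sum\re(\text{exponents on }V').
\]
Each of the two sums contributes less than $\rk V'$. The second is zero if the monodromy is trivial.
\end{proof}

\subsection{Proof of Theorems \ref{thm:double} and \ref{thm:line}}

\textbf{Step 1: The splitting type.} Let $d_1\ge\dots\ge d_n$ be the splitting type of $E(\Lambda,L^0)$. If $d_k-d_{k+1}\ge r+1$, then $b_1,\dots,b_k$ span a subconnection. Its slope exceeds that of the quotient by at least $2$, contrary to Proposition \ref{prop:cyclic}. So all differences $d_k-d_{k+1}$ are at most $r$.

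If the monodromy is trivial, then $\theta\Lambda\subset z\Lambda$, so the $c_{ij}$ in \eqref{eq:gap} are divisible by $z$. A difference $d_k-d_{k+1}\ge r$ then already gives a subconnection, whose slope exceeds that of the quotient by at least $1$. So in this case all differences are at most $r-1$.

\textbf{Step 2: An opposite flag.} The operator $T$ acts linearly on $H=L^0/z^{-1}L^0$ and has a cyclic vector. Thus $H$ is a quotient of $\CC[\tau]$, with $T$ acting as $\tau$. We claim that the vectors
\[
u\wedge Tu\wedge\dots\wedge T^{k-1}u\qquad(u\in H)
\]
span $\bigwedge^kH$. Identify $\bigwedge^k\CC[\tau]$ with the alternating polynomials in $\tau_1,\dots,\tau_k$. The displayed vector becomes the Vandermonde determinant times $\prod_iu(\tau_i)$. By polarisation, these products span the symmetric polynomials, which proves the claim.

Hence, for generic $u$ and every $k$, the vectors $u,\dots,T^{k-1}u$ and the images of $g_1,\dots,g_{n-k}$ form a basis of $H$. Lift $u$ to $v'\in L^0$ and put $e_i=T^{n-i}v'$. By Lemma \ref{lem:perm}, the lattice $L$ spanned by the $z^{-d_i}e_i$ gives a trivial bundle $E(\Lambda,L)$.

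\textbf{Step 3: The order of the pole.} For $i\ge2$ we have
\[
\theta(z^{-d_i}e_i)=z^{\,r+d_{i-1}-d_i}\cdot z^{-d_{i-1}}e_{i-1}-d_i\,z^{-d_i}e_i,
\]
while $\theta(z^{-d_1}e_1)\in z^{r-d_1}L^0\subset z^rL$. By Step 1, $L$ is a $2r$-lattice. This proves the upper bound in Theorem \ref{thm:double}.

If the monodromy is trivial, $L$ is a $(2r-1)$-lattice. The matrix of the resulting standard form is divisible by $z$, and dividing by $z$ gives the upper bound in Theorem \ref{thm:line}.

\textbf{Step 4: The lower bounds.} For $m=2r+2$, the inequality \eqref{eq:ineq} gives $R-r>(r-1)/2$. Hence $R\ge3r/2$, which completes the proof of Theorem \ref{thm:double}.

Finally, consider $y'''=z^{3d-1}y$ with $d=r-1\ge1$. Let $\Lambda$ be the span of $u_0=y$, $u_1=y'$ and $u_2=y''$. It is the only lattice stable under $d/dz$. Use \eqref{eq:rho} with $m=3$ and $\rho_i=(3d-1)i$. The operator $d/dz$ raises $\rho$ by $3d-1$, so the exponential factors have degree $r-\frac13$.

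An equivalent polynomial system of degree at most $D$, where $D\ge d$, gives a lattice $L$ complementary to $\Lambda$ and stable under $z^{-D}d/dz$. This operator lowers $\rho$ by $3(D-d)+1$. Put $j=\max\rho(L)$. By Sylvester's formula, $6d-5$ is not a value of $\rho$ on $\Lambda$, so $j\ge6d-5$. Since $u_0\notin L$, Lemma \ref{lem:semigroup} gives $j<6(D-d)$. Hence $D\ge2d=2r-2$. \qed

\begin{rem}
Suppose that all differences $d_k-d_{k+1}$ equal $r$. Then $T$ is tridiagonal in a basis of $H$ adapted to both flags of Step 2, and its characteristic polynomial is a continuant. In this case Step 2 is Lanczos' tridiagonalisation \cite{La}.
\end{rem}

\subsection{Towards the optimal degree}
Two questions are not settled here. First, for arbitrary monodromy, Theorem \ref{thm:double} places the best bound independent of $n$ between $3r/2$ and $2r$. This determines it only for $r=1$. Second, our untwisted counterexample uses many exponential factors. We do not know whether degree $r$ suffices for all systems with the two exponential factors $\pm z^r$, which is the case governed by Euler continuants. By Case 1 of Section \ref{sec:positive}, it does suffice when all composition factors have rank at most two.

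\end{document}
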